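\documentclass[a4paper,11pt,reqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,dsfont,hyperref}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\1}{\mathds{1}}
\newcommand{\tr}{\mathrm{Tr}\,}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ao}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{The Phonon Exponent for the Free Energy of\\ Lattice Bose Gases at Low Temperature}
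\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Bose--Hubbard gas in dimension $d\ge3$ in the thermodynamic limit, with the density and a weak repulsion held fixed. We prove that, as $T\to0$, the thermal part of the free energy is $T^{d+1+o(1)}$ and the entropy is $T^{d+o(1)}$. These are the exponents of Landau's phonon theory. In particular the gas obeys the third law of thermodynamics. The main step bounds the logarithm of the partition function by the thermal energy, with no approximation of the ground state.
\end{abstract}

\section{Introduction}

\subsection{Setting and main result}

Let $n$ bosons move on the discrete torus $\Lambda=(\mathbb Z/L\mathbb Z)^d$, $d\ge 3$, and repel each other with strength $U>0$ when they share a site. This is the Bose--Hubbard model. Its Hamiltonian
\begin{equation}
H_n=\sum_{i=1}^n-\Delta_{x_i}+U\sum_{1\le i<j\le n}\delta_{x_i,x_j}
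\end{equation}
acts on the symmetric functions in $\ell^2(\Lambda^n)$, with $-\Delta\psi(x)=\sum_{y\sim x}(\psi(x)-\psi(y))$. The free energy per site at density $\rho>0$ and temperature $T>0$ is
\begin{equation}
f(\rho,T)=\lim_{L\to\infty,\ n/L^d\to\rho}-\frac{T}{L^d}\log\tr e^{-H_n/T},
\end{equation}
and $f(\rho,0)$ is the ground state energy per site. The entropy $s(\rho,T)$ is either one-sided derivative of $-f$ in $T$.

For a dilute gas in $\mathbb R^3$ with scattering length $\ao$, the theory of Lee, Huang and Yang \cite{LHY} gives
\begin{equation}\label{eq:LHY}
f(\rho,T)\simeq4\pi\ao\rho^2\Big(1+\frac{128}{15\sqrt\pi}(\rho\ao^3)^{1/2}\Big)+\frac{T}{(2\pi)^3}\int_{\mathbb R^3}\log\Big(1-e^{-\sqrt{|p|^4+16\pi\rho\ao p^2}/T}\Big)dp .
\end{equation}
At $T=0$ this was proved in \cite{YY,FS}; the upper bound for hard spheres is in \cite{BBCOS}. For $T\lesssim\rho\ao$, the lower bound is due to Haberberger, Hainzl, Nam, Seiringer and Triay \cite{HHNST} (see \cite{FJGMOT} for strong potentials), and the upper bound to Haberberger, Hainzl, Schlein and Triay \cite{HHST}. On lattices, the leading term at $T=0$ was obtained in \cite{MNW}.

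The integral in \eqref{eq:LHY} expresses the idea that the thermal excitations of a superfluid are sound waves. For $T\ll\rho\ao$ it reduces to Landau's law \cite{Landau}
\begin{equation}\label{eq:Landau}
f(\rho,T)-f(\rho,0)\simeq-\frac{\pi^2}{90\,c^3}\,T^4,
\end{equation}
where $c$ is the speed of sound. An ideal gas has $T^{5/2}$ instead. One expects \eqref{eq:Landau} to hold as $T\to0$ at \emph{fixed} density and interaction, both in the continuum and on a lattice. The results above do not reach this limit. Their remainder, of order $\ao\rho^2(\rho\ao^3)^{1/2+\epsilon}$, is independent of $T$. They therefore do not even show that the entropy tends to zero (see \cite{AL} on the status of the third law).

The hard half of \eqref{eq:Landau} is the lower bound on $f(\rho,T)$. It requires showing that there are essentially no low-lying states other than phonons, for which Feynman \cite{Feynman} gave a physical argument. The analogous spin-wave law is known for the Heisenberg ferromagnet \cite{CGS,Klippel}, whose ground states are explicit. Here the ground state is unknown, and any approximation to it makes an error much larger than $T^4$. Our result is the following.

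\begin{theorem}\label{thm:main}
Let $d\ge3$ and $g>0$. There is $U_0>0$ with the following property. Fix $0<U\le U_0$ and $\rho=g/U$. Then for every $\eps>0$ and all sufficiently small $T>0$,
\begin{equation}\label{eq:main}
T^{d+1+\eps}\le f(\rho,0)-f(\rho,T)\le T^{d+1-\eps},\qquad T^{d+\eps}\le s(\rho,T)\le T^{d-\eps}.
\end{equation}
\end{theorem}

We comment on the scope of the theorem. The parameter $g=U\rho$ is the mean-field energy, and it is arbitrary. In $d=3$ one has $\ao\simeq U/8\pi$, so the condition on $U$ says that $\rho\ao^3$ is small at a given healing length. The threshold $U_0$ does not depend on $\eps$ or $T$, and the volume is sent to infinity first.

The theorem determines the exponent in \eqref{eq:Landau}. It does not give the constant, and we do not remove the factors $T^{\pm\eps}$. It does not cover the continuum gas, because Section~\ref{sec:poincare} uses that the interaction is on-site.

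\subsection{Periodic boxes and grand canonical ensemble}

We work on Fock space and break the gauge symmetry with a very small field $h$:
\begin{equation}\label{eq:H}
H=\sum_{x,y}(-\Delta)_{xy}\,a_x^*a_y+\sum_x\Big[\frac U2n_x(n_x-1)-\mu n_x-h(a_x+a_x^*)\Big],\qquad n_x=a_x^*a_x .
\end{equation}
Let $E_0$ be the lowest eigenvalue of $H$. Put $Z=Z(\beta)=\tr e^{-\beta H}$ and $\Gamma=e^{-\beta H}/Z$, and write $\la\cdot\ra$ for expectation in $\Gamma$. The pressure is $p_{L,h}(\mu,T)=TL^{-d}\log Z(1/T)$, with $p_{L,h}(\mu,0)=-L^{-d}E_0$. Its limit as $L\to\infty$ at $h=0$ is denoted by $p(\mu,T)$. The next statement is standard and is proved in Appendix~\ref{app:loc}.

\begin{proposition}[Comparison to periodic boxes]\label{prop:loc}
Let $U$ be small enough, $\rho=g/U$ and $0\le T\le1$. Then
\[
f(\rho,T)=\max_{g/2\le\mu\le2g}\big[\mu\rho-p(\mu,T)\big].
\]
For $\mu$ in this interval and $0\le h\le1$, we have $|p(\mu,T)-p_{L,h}(\mu,T)|\le C(h+1/L)$.
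\end{proposition}

It is thus enough to treat $L$ and $1/h$ that are powers of $\beta$. We will assume
\begin{equation}\label{eq:scales}
g/2\le\mu\le2g,\qquad\beta^{-d-3}\le h\le\beta^{-d-2},\qquad h^{-4}\le L\le2h^{-4},\qquad L\in r\mathbb N,
\end{equation}
where the integer $r=r(d,g)$ is chosen in Appendix~\ref{app:apriori}. Most of the paper is devoted to the following estimates, in which $S$ is the von Neumann entropy.

\begin{proposition}[Bounds on periodic boxes]\label{prop:box}
Let $U\le U_0(d,g)$ and $\eps>0$. For $\beta$ large, uniformly under \eqref{eq:scales}, the following holds.

(a) For every integer $1\le R\le\beta/4$,
\begin{equation}\label{eq:entropy-energy}
\log Z+\beta E_0\le C_\eps\beta^\eps\big[R\,(\la H\ra-E_0)+L^dR^{-d}\big].
\end{equation}

(b) There is a state $\Gamma'$ with
\[
\tr H\Gamma'\le\la H\ra+CL^d\beta^{-d-1},\qquad S(\Gamma')\ge S(\Gamma)+c_\eps L^d\beta^{-d-\eps}.
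\]
\end{proposition}

\subsection{Proof of Theorem \ref{thm:main}}

Let $\eps$ be small. Given a small $T$, take $h=T^{d+2}$ and $L$ as in \eqref{eq:scales}. Then \eqref{eq:scales} holds for all $\beta\in[1/(2T),1/T]$. The function $\phi(\beta)=\log Z(\beta)+\beta E_0$ is nonnegative and decreasing, with $-\phi'=\la H\ra-E_0$ and $\phi(1)\le CL^d$. With $R=\lfloor T^{-1+2\eps}\rfloor$, \eqref{eq:entropy-energy} gives
\[
\phi\le-C_\eps T^{-1+\eps}\phi'+C_\eps L^dT^{d-(2d+1)\eps}
\]
on this interval. By Gr\"onwall's lemma,
\[
\phi(1/T)\le C_\eps L^d\big(T^{d-(2d+1)\eps}+e^{-c_\eps T^{-\eps}}\big).
\]
Since $p_{L,h}(\mu,T)-p_{L,h}(\mu,0)=TL^{-d}\phi(1/T)$, Proposition~\ref{prop:loc} yields
\[
p(\mu,T)-p(\mu,0)\le C_\eps T^{d+1-(2d+1)\eps}.
\]

For the opposite bound take $\beta=T^{-1-\eps}$ and $h=\beta^{-d-2}$, and apply (b) with $\eps/4$ in place of $\eps$. Since $T\ge1/\beta$, we have $\la H\ra-TS(\Gamma)\le E_0$. The Gibbs variational principle gives
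\[
p_{L,h}(\mu,T)-p_{L,h}(\mu,0)\ge c_\eps T\beta^{-d-\eps/4}-C\beta^{-d-1}.
\]
For small $T$, the first term dominates both the second and the error in Proposition~\ref{prop:loc}.

Both bounds are uniform in $\mu\in[g/2,2g]$, so they hold for $f(\rho,0)-f(\rho,T)$ as well. Finally, $f$ is concave and nonincreasing in $T$. Hence
\[
f(\rho,0)-f(\rho,T)\le Ts(\rho,T)\le f(\rho,0)-f(\rho,2T).
\]
As $\eps$ is arbitrary, \eqref{eq:main} follows.\qed

\subsection{Strategy of the proof of Proposition \ref{prop:box}}

Inequality \eqref{eq:entropy-energy} is what one expects of a phonon gas. There are $L^dR^{-d}$ modes of wavelength above $R$, and every other excitation costs an energy of at least $1/R$. We prove it without introducing such modes.

The Gibbs state defines a random configuration $X_t$ of particles, periodic in the imaginary time $t$. Jensen's inequality shows that the left side of \eqref{eq:entropy-energy} is at most the mutual information between $X_0$ and $X_{\beta/2}$. This removes the ground state from the problem. Three estimates then control the information.

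First, adding, removing or moving a few particles changes the weight of a typical configuration by a factor $\beta^{o(1)}$ (Lemma~\ref{lem:ratio}). This is where weak coupling and $d\ge3$ are needed. We shift particles along a random route and average over routes before taking a second moment. This method comes from \cite{BPP,HM,AMMSS,GS}. It was used to prove condensation of hard spheres in \cite{OAI}. Our version works with exactly independent particles and gives all moments.

Second, $X_{\beta/2}$ satisfies a Poincar\'e inequality with the phonon scaling (Lemma~\ref{lem:poincare}). This is the main new ingredient. The heat kernel of $H$ is Lorentzian in the sense of \cite{BH}; see also \cite{ALOV}. This property is a discrete substitute for log-concavity, and it gives a variance bound of Brascamp--Lieb type \cite{BL}. We estimate the inverse Hessian in that bound through a Riccati inequality, in which the repulsion supplies the good term. The related Lee--Yang property was recently used to prove spectral gaps for spin systems in a field \cite{RT,BGLW}.

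Third, we prove an infrared bound, which controls the long wavelengths (Lemma~\ref{lem:IR}).

To pass from variances to information we reveal $X_0$ gradually through Gaussian noise, as in \cite{GSV} and in Eldan's stochastic localization \cite{Eldan}. The gradients in the Poincar\'e inequality then integrate to a Fisher information, which is bounded by $\la H\ra-E_0$.

\medskip
\textit{Organization of the paper.} Section~\ref{sec:main} states the three lemmas and derives Proposition~\ref{prop:box} from them. Section~\ref{sec:poincare} proves the Lorentzian property and Lemma~\ref{lem:poincare}. Section~\ref{sec:IR} proves Lemma~\ref{lem:IR}, and Section~\ref{sec:ratio} proves Lemma~\ref{lem:ratio}. The appendices contain a priori bounds and the proof of Proposition~\ref{prop:loc}.

\section{The entropy--energy inequality}\label{sec:main}

From now on we assume \eqref{eq:scales}, with $\beta$ large and $U$ small.

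\subsection{World lines}

We realize Fock space as $\ell^2(\mathbb N_0^\Lambda)$ with the weight $1/n!=\prod_x1/n_x!$. We write $|n|=\sum_xn_x$, and $n\pm x$ for $n$ with one particle added or removed at $x$. Then
\[
(a_x\psi)(n)=\psi(n+x),\qquad(a_x^*\psi)(n)=n_x\psi(n-x).
\]
Add a symbol $o$ to $\Lambda$, and set $\Lambda_o=\Lambda\cup\{o\}$, $a_o=a_o^*=1$, $n\pm o=n$ and $n_o=1$. With these conventions,
\begin{equation}\label{eq:Hform}
(H\psi)(n)=V(n)\psi(n)-\sum_{j,k\in\Lambda_o}\kappa_{jk}n_j\psi(n-j+k).
\end{equation}
Here $V(n)=\sum_x[(2d-\mu)n_x+\frac U2n_x(n_x-1)]$. The amplitudes are $\kappa_{xy}=1$ for neighbors, $\kappa_{xo}=\kappa_{ox}=h$, and zero otherwise.

Define the symmetric, strictly positive kernel $K_t$ by $(e^{-tH}\psi)(n)=\sum_mK_t(n,m)\psi(m)/m!$. The weights $Z^{-1}\prod_iK_{t_{i+1}-t_i}(n^{i+1},n^i)/n^i!$ are the finite-dimensional distributions of a stationary $\beta$-periodic process $X_t$, whose law we call $\Prob$.

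Given the configurations at the ends of a time window, we may label the particles and use the Feynman--Kac formula. Each jump of a particle to a neighboring site has weight $1$, and each birth or death has weight $h$. The times of these events are integrated with Lebesgue measure, and there is an overall factor $e^{-\int V(X_s)ds}$.

We write $A\lesssim B$ if $A\le C_\eps\beta^\eps B$ for every $\eps>0$. A quantity is \emph{negligible}, written $O(\beta^{-\infty})$, if it is smaller than every power of $1/\beta$. A random variable $\xi$ is \emph{tame} if $\|\xi\|_p\lesssim1$ for every $p<\infty$. Tameness is preserved by products, averages and conditional expectations, and by maxima over polynomially many uniformly tame variables. If $\xi$ is tame, $Y\ge0$ and $\|Y\|_2\le\beta^C$, then splitting at $|\xi|=\beta^\eps$ gives
\begin{equation}\label{eq:rule}
\E\,\xi Y\lesssim\E Y+O(\beta^{-\infty}).
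\end{equation}

\subsection{Three estimates}

For $\beta/4\le t\le3\beta/4$, put $\psi_t=K_t(\cdot,X_0)$ and $\wt\psi_t=K_{\beta-t}(\cdot,X_0)$. Let $\sR_t$ be the largest of the numbers
\[
1+\max_xX_t(x),\qquad\Big(\frac{\psi_t(n)}{\psi_t(X_t)}\Big)^{\pm1},\qquad\Big(\frac{\wt\psi_t(n)}{\wt\psi_t(X_t)}\Big)^{\pm1},
\]
where $n$ ranges over the configurations with $\|n-X_t\|_1\le3$.

\begin{lemma}\label{lem:ratio}
$\sR_t$ is tame, uniformly in $t$.
\end{lemma}

From here until Section~\ref{sec:ratio} we abbreviate $X=X_0$ and $X'=X_{\beta/2}$, and we put $\nabla_yF(n)=F(n+y)-F(n)$. For $s>0$ and $\lambda\in\mathbb R^\Lambda$, let
\[
D(n)=\prod_xe^{\lambda_xn_x-sn_x^2/2},
\]
and let $\Prob_D$ be the probability measure proportional to $D(X)\Prob$.

\begin{lemma}\label{lem:poincare}
Let $1\le R\le\beta/4$ and $\sW=R^{-1}\int_{\beta/2-R}^{\beta/2}\sR_t^4\,dt$. For every $D$ and every square integrable $F=F(X')$,
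\[
\Var_D(F)\le C\,\E_D\,\sW\Big[\frac1R\sum_y(\nabla_yF)^2+R\sum_{y\sim y'}(\nabla_yF-\nabla_{y'}F)^2\Big].
\]
\end{lemma}

For a cube $Q$ of integer side $R$, let $\varphi=R^{-d}\1_Q$ and $a(\varphi)=\sum_x\varphi_xa_x$. Define
\[
A_Q=i\big(a(\varphi)-a^*(\varphi)\big),\qquad u_y=\frac{K_{\beta/2}(X'+y,X)}{K_{\beta/2}(X',X)},\qquad u_Q=\sum_y\varphi_yu_y .
\]

\begin{lemma}\label{lem:IR}
For $R\le\beta/4$ we have $\la A_Q^2\ra\lesssim R^{1-d}$ and $\E\Var(u_Q|X')\lesssim R^{1-d}$.
\end{lemma}

\subsection{Proof of Proposition \ref{prop:box}}

\emph{Reduction to mutual information.} Let $k(n,m)$ be the matrix of $e^{-\beta H/2}$ in the orthonormal occupation basis. The pair $(X,X')$ has law $k^2/Z$; call its marginal $P$. Let $\Phi$ be the unit vector with coefficients $\sqrt P$. By Jensen's inequality,
\[
e^{-\beta E_0/2}\ge\la\Phi,e^{-\beta H/2}\Phi\ra=\E\,\frac{Z\sqrt{P(X)P(X')}}{k(X,X')}\ge Z^{1/2}e^{-I/2},
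\]
where $I$ is the mutual information between $X$ and $X'$. Thus
\begin{equation}\label{eq:MI}
\log Z+\beta E_0\le I .
\end{equation}

\emph{The energy.} Put $\bar u_y=\E[u_y^2|X']^{1/2}$ and $v_y=u_y/\bar u_y$. These variables and their inverses are tame. We have
\[
\la a_y^*a_{y'}\ra=\E u_yu_{y'},\qquad\la a_y\ra=\E u_y .
\]
The same formulas hold in the state $\Phi$ with $\bar u$ in place of $u$, and $V$ has the same expectation in both states. Since $\E[v_y^2|X']=1$ and $\E u_y\le\E\bar u_y$,
\[
\la H\ra-E_0\ge\la H\ra-\la\Phi,H\Phi\ra\ge\frac12\sum_{y\sim y'}\E\,\bar u_y\bar u_{y'}(v_y-v_{y'})^2,
\]
where the sum is over ordered pairs. By \eqref{eq:rule},
\begin{equation}\label{eq:fisher}
\mathcal G:=\sum_{y\sim y'}\E(v_y-v_{y'})^2\lesssim\la H\ra-E_0+O(\beta^{-\infty}).
\end{equation}

For a cube $Q$ of side $R$, let $v_Q=u_Q/\sum_y\varphi_y\bar u_y$. This is a convex combination of the $v_y$, $y\in Q$, with weights at most $R^{-d}\sR_{\beta/2}\max_y\bar u_y^{\pm1}$ up to tame factors. The discrete Poincar\'e inequality in $Q$ therefore bounds $\sum_{y\in Q}(v_y-v_Q)^2$ by a tame factor times $R^2\sum_{y\sim y'\in Q}(v_y-v_{y'})^2$. The denominator of $v_Q$ depends only on $X'$, so Lemma~\ref{lem:IR} gives $\E\Var(v_Q|X')\lesssim R^{1-d}$. Moreover,
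\[
\E[(v_y-1)^2|X']=2-2\E[v_y|X']\le2\Var(v_y|X').
\]
Averaging over the translates of $Q$, we obtain
\begin{equation}\label{eq:depletion}
\sum_y\E(v_y-1)^2\lesssim R^2\mathcal G+L^dR^{1-d}.
\end{equation}

\emph{Revealing $X$.} Let $Y_s=sX+B_s$, with $B$ an independent Brownian motion in $\mathbb R^\Lambda$. Given $Y_s$, the law of the world lines is $\Prob_D$ with $\lambda=Y_s$. The identity of \cite{GSV} states that
\[
I(X;Y_S)=\frac12\int_0^S\E\,|X-\E[X|Y_s]|^2ds .
\]
Subtract from it the same identity conditioned on $X'$, and let $S\to\infty$. This gives
\begin{equation}\label{eq:IMMSE}
I=\frac12\int_0^\infty\sum_x\E\Var\big(F_s^x(X')\,\big|\,Y_s\big)\,ds,\qquad F_s^x(n)=\E[X(x)|X'=n,Y_s].
\end{equation}

Let $\cF_s$ be generated by $X'$ and $(Y_{s'})_{s'\le s}$, and put
\[
\zeta_y(s)=\E[v_y^2|\cF_s],\qquad C_y(s)=\Cov(X,v_y^2|\cF_s)\in\mathbb R^\Lambda .
\]
Adding a particle at $y$ to $X'$ tilts the conditional law of $X$ by $u_y^2$. Hence the vector $(\nabla_yF_s^x)_x$ equals $C_y/\zeta_y$.

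By It\^o's formula, $\zeta_y$ is a martingale with $\zeta_y(0)=1$ and $d\zeta_y=C_y\cdot d\wt B$, where $\wt B_s=Y_s-\int_0^s\E[X|\cF_{s'}]ds'$ is a Brownian motion. Writing $[\,\cdot\,]$ for total quadratic variation, we get
\begin{align*}
\int_0^\infty\Big|\frac{C_y}{\zeta_y}\Big|^2ds&\le[\zeta_y]\sup_s\zeta_y^{-2},\\
\int_0^\infty\Big|\frac{C_y}{\zeta_y}-\frac{C_{y'}}{\zeta_{y'}}\Big|^2ds&\le2[\zeta_y-\zeta_{y'}]\sup_s\zeta_y^{-2}+2[\zeta_{y'}]\sup_s(\zeta_y\zeta_{y'})^{-2}\sup_s(\zeta_y-\zeta_{y'})^2 .
\end{align*}
By the inequalities of Jensen, Doob and Burkholder, $\sup_s\zeta_y^{-1}$ and $[\zeta_y]$ are tame. Also $\E[\zeta_y]\le\E(v_y^2-1)^2$, and both $[\zeta_y-\zeta_{y'}]$ and $\sup_s(\zeta_y-\zeta_{y'})^2$ have expectation at most $4\E(v_y^2-v_{y'}^2)^2$. We insert Lemma~\ref{lem:poincare} into \eqref{eq:IMMSE} and use \eqref{eq:rule}, with the result
\[
I\lesssim R^{-1}\sum_y\E(v_y-1)^2+R\,\mathcal G+O(\beta^{-\infty}).
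\]
Together with \eqref{eq:MI}, \eqref{eq:fisher} and \eqref{eq:depletion}, this proves (a).

\medskip
\emph{Proof of (b).} Let $R=\lfloor\beta/4\rfloor$ and $\vartheta=R^{(1-d)/2}$. Choose $cL^dR^{-d}$ cubes $Q_l$ of side $R$ whose $2R$-neighborhoods are disjoint. Let $\chi_l(x)=(1-\mathrm{dist}(x,Q_l)/R)_+$. For independent uniform signs $\sigma_l$, set
\[
\mathcal U=\exp\Big(i\vartheta\sum_{l,x}\sigma_l\chi_l(x)n_x\Big),\qquad\Gamma'=\E_\sigma\,\mathcal U\Gamma\mathcal U^* .
\]
Since $\Gamma$ is real and $\la n_x\ra\le C$ by \eqref{eq:density}, the energy increases by at most $C\vartheta^2(R^{d-2}+hR^d)\le C/R$ per cube. This is the first claim.

Now measure the commuting observables $A_{Q_l}$, with outcomes $O_l$. We have
\[
\mathcal U^*A_{Q_l}\mathcal U=\cos\vartheta\,A_{Q_l}-\sigma_l\sin\vartheta\,\big(a(\varphi_l)+a^*(\varphi_l)\big).
\]
By Lemmas~\ref{lem:ratio} and \ref{lem:IR}, $|\E\sigma_lO_l|=2\sin\vartheta\,\E u_y\gtrsim\vartheta$ and $\E O_l^2\lesssim\vartheta^2$. By Cauchy--Schwarz, the laws of $O_l$ given $\sigma_l=\pm1$ are at total variation distance $\gtrsim1$. Pinsker's inequality then gives $I(\sigma_l;O_l)\gtrsim1$. Holevo's bound and the independence of the signs imply
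\[
S(\Gamma')-S(\Gamma)\ge I(\sigma;O)\ge\sum_lI(\sigma_l;O_l)\gtrsim L^d\beta^{-d}.\tag*{\qed}
\]

\section{The Poincar\'e inequality}\label{sec:poincare}

\subsection{The Lorentzian property}

On functions $\Psi(n,m)$ of two configurations, define the commuting operators
\[
\partial_j\Psi(n,m)=\Psi(n+j,m)\quad(j\in\Lambda_o),\qquad\partial_{x'}\Psi(n,m)=m_x\Psi(n,m-x)\quad(x\in\Lambda).
\]
Here $x'$ is a second copy of the index $x$. For a real vector $\xi$ with all these indices, let $\partial_\xi=\sum_\alpha\xi_\alpha\partial_\alpha$. Define the symmetric matrix $M(n,m)$ by $\la\xi,M\xi\ra=\partial_\xi^2\Psi(n,m)$.

We call a symmetric matrix \emph{Lorentzian} if it has at most one positive eigenvalue; equivalently, if it is nonpositive on some hyperplane. We call $\Psi>0$ Lorentzian if every $M(n,m)$ is. For a Lorentzian matrix $M$,
\begin{equation}\label{eq:RCS}
M_{\alpha\alpha}\la\xi,M\xi\ra\le(M\xi)_\alpha^2\qquad\text{if }M_{\alpha\alpha}>0 .
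\end{equation}
Moreover, if $M_{\alpha\alpha}\ge0$ and row $\alpha$ is not zero, then
\begin{equation}\label{eq:hyper}
(M\xi)_\alpha=0\quad\Longrightarrow\quad\la\xi,M\xi\ra\le0 .
\end{equation}
Indeed, otherwise $M$ is nonpositive on the $M$-orthogonal complement of $\xi$. This complement contains the basis vector $e_\alpha$, which forces $Me_\alpha=0$.

\begin{lemma}\label{lem:lor}
For $t,t'>0$, the kernels of $e^{-tH}$ and $e^{-tH}De^{-t'H}$ are Lorentzian.
\end{lemma}

\begin{proof}
Let $\Psi$ be Lorentzian, and let operators act on the variable $n$. For $j\ne k$ in $\Lambda_o$ and $\epsilon>0$,
\[
\partial_\xi^2(1+\epsilon a_j^*a_k)\Psi(n)=\partial_\xi^2\Psi(n)+\epsilon n_j\partial_\xi^2\Psi(n-j+k)+2\epsilon\xi_j\1_{j\ne o}\,\partial_k\partial_\xi\Psi(n).
\]
On the hyperplane $\partial_k\partial_\xi\Psi(n)=0$ we also have $\partial_j\partial_\xi\Psi(n-j+k)=0$. By \eqref{eq:hyper}, the right side is nonpositive there. So $1+\epsilon a_j^*a_k$ preserves the Lorentzian property.

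Multiplication by $D$ or by $e^{-\epsilon V}$ preserves it too. It conjugates $M$ by a positive diagonal matrix and then lowers the entries $M_{xx}$.

We start from the kernel $\Psi$ of $e^{\epsilon\sum_xa_x^*}e^{\epsilon\sum_xa_x}$, for which
\[
\sum_n\Psi(n,m)\frac{z^n}{n!}=e^{\epsilon\sum_xz_x}\prod_y(z_y+\epsilon)^{m_y}.
\]
For $m=0$ its matrices have rank one. Furthermore,
\[
\partial_\xi^2\Psi(\cdot,m+y)=(\epsilon+a_y^*)\partial_\xi^2\Psi(\cdot,m)+2(\xi_y+\xi_{y'})\partial_\xi\Psi(\cdot,m).
\]
The argument above, with $k=o$, and induction on $|m|$ show that $\Psi$ is Lorentzian. The property is closed under pointwise limits. The lemma follows from Trotter's formula and the limit $\epsilon\to0$; both converge entrywise by dominated convergence in the path expansion.
\end{proof}

In particular, $\psi=K_t(\cdot,m)$ satisfies, for real $\varphi$ and $j,k\in\Lambda_o$,
\begin{equation}\label{eq:logconc}
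\psi\cdot a(\varphi)^2\psi\le(a(\varphi)\psi)^2,\qquad\psi(n+2j)\psi(n+2k)\le\psi(n+j+k)^2 .
\end{equation}

\subsection{A Brascamp--Lieb inequality}

Let $\Psi_t$ be the kernel of $e^{-tH}De^{-\beta H/2}$, and let $M$ be its matrix. For $\eta\in\mathbb R^\Lambda$, define the vector $b$ by $b_x=\eta_x\Psi_t(n+x,m)$ and $b_o=b_{x'}=0$. Set
\begin{equation}\label{eq:q}
q_t^\eta(n,m)=\sup\big\{\la\xi,M\xi\ra+2\la\xi,b\ra:\ (M\xi)_o=0\big\}.
\end{equation}
We will prove in the next subsection that
\begin{equation}\label{eq:qbound}
\frac{q^\eta_{\beta/2}(m,m)}{\Psi_{\beta/2}(m,m)}\le C\,\E_D[\sW|X'=m]\,\big(R^{-1}|\eta|^2+R\la\eta,-\Delta\eta\ra\big).
\end{equation}
Here we show that \eqref{eq:qbound} implies Lemma~\ref{lem:poincare}. We may assume that the right side in that lemma is finite.

Write $\Psi=\Psi_{\beta/2}$. Let $q(m,m)$ be given by \eqref{eq:q} with $\eta_y=\nabla_yF(m)$, and let $q=0$ off the diagonal. Introduce one more index $*$ by declaring
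\[
\partial_*\Psi=F(n)\Psi,\qquad\partial_*^2\Psi=F(n)^2\Psi-q .
\]
The enlarged matrix is Lorentzian at every point $(m,m)$. To see this, replace the basis vector $e_*$ by $e_*-F(m)e_o$. The new row becomes $(b,-q)$, and by \eqref{eq:q} the form is nonpositive on the hyperplane $(M\xi)_o=0$.

Let $\mathcal T_x$ be the shift $(n,m)\mapsto(n+x,m+x)$, acting on the three functions $\Psi,\partial_*\Psi,\partial_*^2\Psi$. Then
\[
\partial_\xi^2(1+\epsilon\mathcal T_x)\Psi(m,m)=\partial_\xi^2\Psi(m,m)+\epsilon\,\partial_\xi^2\Psi(m+x,m+x)-2\epsilon\xi_{x'}\partial_x\partial_\xi\Psi(m,m),
\]
and
\[
\partial_{x'}\partial_\xi\Psi(m+x,m+x)=(m_x+1)\,\partial_x\partial_\xi\Psi(m,m).
\]
By \eqref{eq:hyper}, the first expression is nonpositive when $\partial_x\partial_\xi\Psi(m,m)=0$. Thus $1+\epsilon\mathcal T_x$ preserves the Lorentzian property on the diagonal. This step is a version of the Lieb--Sokal lemma \cite{LS}.

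Apply $\prod_x(1+\mathcal T_x/k)^k$, evaluate at $(0,0)$, keep only the indices $o$ and $*$, and let $k\to\infty$. Each entry converges to the sum over the diagonal with weight $1/m!$. Under $\Prob_D$, the law of $X'$ is proportional to $\Psi(m,m)/m!$. Hence the matrix
\[
\begin{pmatrix}1&\E_DF\\ \E_DF&\E_D[F^2-q/\Psi]\end{pmatrix}
\]
is Lorentzian, and its determinant is nonpositive. This says that $\Var_D(F)\le\E_D[q/\Psi]$, and Lemma~\ref{lem:poincare} follows from \eqref{eq:qbound}.

\subsection{The Riccati inequality}

It remains to prove \eqref{eq:qbound}. Fix $m$ and $\eta$, put $\eta_o=0$, and suppress $m$ from the notation. For $\beta/2-R\le t\le\beta/2$, let
\[
\sR=\sR(t,n)=\E_D[\sR_t|X_t=n,X'=m].
\]
A ratio $\Psi_t(n')/\Psi_t(n)$ is the conditional expectation of $\psi_t(n')/\psi_t(n)$ under the same conditioning. By Jensen's inequality, it lies in $[1/\sR,\sR]$ when $\|n'-n\|_1\le3$. Also $1+\max_xn_x\le\sR$.

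From \eqref{eq:Hform} and $(\partial_t+H)\Psi=0$, we compute
\begin{equation}\label{eq:evol}
(\partial_t+H)M=\sL M+M\sL^T-U\sum_x\Psi(n+2x)\,e_xe_x^T,\qquad(\partial_t+H)b=\sL b+\varrho .
\end{equation}
Here $H$ acts entrywise on the variable $n$. The vectors $\sL\xi$ and $\varrho$ have only the components
\[
(\sL\xi)_x=\sum_{k\in\Lambda_o}\kappa_{xk}\xi_k-(2d-\mu+Un_x)\xi_x,\qquad\varrho_x=\sum_{k\in\Lambda_o}\kappa_{xk}(\eta_x-\eta_k)\Psi(n+k).
\]

The matrix $M$ may be singular, so we regularize it. Let $\Pi$ delete the component $o$, let $M_\delta=M-\delta\Psi(n)\Pi$, and define $q_\delta$ by \eqref{eq:q} with $M_\delta$ in place of $M$. Then $q_\delta\uparrow q$ as $\delta\downarrow0$. The matrix $M_\delta$ is negative definite on the hyperplane in \eqref{eq:q}, and it is invertible. The maximizer is $\xi=\xi(n)=-M_\delta^{-1}b$, and
\begin{equation}\label{eq:xi}
\delta\Psi|\Pi\xi|^2\le q_\delta=\la\xi,b\ra,\qquad\text{so that}\qquad\delta|\Pi\xi|\le\sR|\eta| .
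\end{equation}

For a move $(j,k)$, write $n'=n-j+k$ and $w=\xi(n)-\xi(n')$. Completing the square at $n'$ gives
\[
\la\xi,M_\delta(n')\xi\ra+2\la\xi,b(n')\ra=q_\delta(n')+\la w,M_\delta(n')w\ra .
\]
We differentiate $q_\delta$ at its maximizer and use \eqref{eq:evol}. The terms with $\sL$ cancel, up to the regularization, because $M_\delta\xi=-b$. We find
\begin{equation}\label{eq:riccati}
(\partial_t+H)q_\delta=\sum_{j,k}\kappa_{jk}n_j\la w,M_\delta(n')w\ra+2\la\xi,\varrho\ra-U\sum_x\Psi(n+2x)\xi_x^2+2\delta\Psi\la\xi,\sL\Pi\xi\ra .
\end{equation}
Row $j$ of $M(n')$ equals row $k$ of $M(n)$. Therefore
\[
(M(n')w)_j=(\eta_j-\eta_k)\Psi(n+k)+\delta\Psi(n)(\Pi\xi)_k-\delta\Psi(n')\big[(\Pi\xi)_j-(\Pi w)_j\big].
\]
By \eqref{eq:RCS},
\[
\la w,M_\delta(n')w\ra\le\frac{(M(n')w)_j^2}{\Psi(n+j+k)}-\delta\Psi(n')|\Pi w|^2 .
\]

Suppose first that $\delta\sR^3\le c$, with $c$ small. The term containing $(\Pi w)_j^2$ is then absorbed by $-\delta\Psi(n')|\Pi w|^2$. The other terms containing $\delta$ are at most
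\[
C(\delta^2\sR^4+\delta\sR)\Psi\sum_x\xi_x^2,
\]
and they are absorbed by half of the interaction term in \eqref{eq:riccati}.

Let $\theta(t)=(t-\beta/2+R)/R$. Using $q_\delta=\la\xi,b\ra$ and completing the square in each $\xi_x$, we obtain
\begin{align*}
(\partial_t+H)(\theta^2q_\delta)&\le4\sum_{j,k}\kappa_{jk}n_j\frac{(\eta_j-\eta_k)^2\Psi(n+k)^2}{\Psi(n+j+k)}+\frac2U\sum_x\frac{(\theta\varrho_x+b_x/R)^2}{\Psi(n+2x)}\\
&\le C\sR^4\Psi\big(\la\eta,(h-\Delta)\eta\ra+R^{-2}|\eta|^2\big).
\end{align*}
Where $\delta\sR^3>c$, we apply \eqref{eq:xi} at $n$ and at $n'$ instead. The same bound then holds with an additional term $C\sR^C\Psi|\eta|^2$.

Multiply by $K_{\beta/2-t}(m,n)/n!$, sum over $n$, and integrate over $\beta/2-R\le t\le\beta/2$. The term with $H$ cancels against the time derivative of this kernel. A cutoff in $|n|$ is removed using that $\sR_t$ has all moments. The law of $X_t$ given $X'=m$ is
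\[
\frac{K_{\beta/2-t}(m,n)\Psi_t(n)}{n!\,\Psi_{\beta/2}(m)},
\]
so after division by $\Psi_{\beta/2}(m)$ the right side is a conditional expectation. The additional term vanishes as $\delta\to0$, by dominated convergence. Since $hR^2\le1$, we arrive at \eqref{eq:qbound}.\qed

\section{The infrared bound}\label{sec:IR}

We now prove Lemma~\ref{lem:IR}. Write $A=A_Q=iB$ with $B=a(\varphi)-a^*(\varphi)$, and let
\[
\cC(t)=Z^{-1}\tr e^{-(\beta-t)H}Ae^{-tH}A .
\]
By the spectral theorem, $\cC$ is nonnegative, convex, and nonincreasing on $[0,\beta/2]$.

For $\beta/4\le t\le3\beta/4$, put
\[
\phi_t=\int_{\beta/4}^te^{-(t-s)H}B\psi_s\,ds,\qquad F_t=\phi_t/\psi_t .
\]
All functions below are evaluated at $X_t$. The variable $F_t$ is the conditional expectation of $\int_{\beta/4}^t(B\psi_s/\psi_s)(X_s)ds$ given $X_0$ and $X_t$, so it has all moments. For $j\in\Lambda_o$, let
\[
G_j=F_t(X_t+j)-F_t(X_t),\qquad\omega_j=\frac{\psi_t(X_t+j)}{\psi_t(X_t)},\qquad\wt\omega_j=\frac{\wt\psi_t(X_t+j)}{\wt\psi_t(X_t)} .
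\]
Shifting the summation variable $n$ gives the two identities
\begin{align*}
\int_{\beta/4}^t\cC(t-s)\,ds&=-\E\frac{B\phi_t}{\psi_t}=-\E\,F_t\frac{B\psi_t}{\psi_t}-\E\sum_x\varphi_x(\omega_x+\wt\omega_x)G_x,\\
\frac d{dt}\E F_t^2&=2\,\E\,F_t\frac{B\psi_t}{\psi_t}-\E\sum_{j,k}\kappa_{jk}\wt\omega_j\omega_k(G_j-G_k)^2 .
\end{align*}
The last sum is at least $2\sR_t^{-2}\la G,(h-\Delta)G\ra$.

We eliminate the common term, integrate in $t$, and complete the square in $G$. We use that $F_{\beta/4}=0$ and that $(h-\Delta)^{-1}$ has a positive kernel. The result is
\[
\int_0^{\beta/2}(\beta/2-t)\,\cC(t)\,dt\le\la\varphi,(h-\Delta)^{-1}\varphi\ra\int_{\beta/4}^{3\beta/4}\E\,\sR_t^4\,dt\lesssim\beta R^{2-d}.
\]
In the last step we split the Fourier sum at $|p|=1/R$, which gives $\la\varphi,(h-\Delta)^{-1}\varphi\ra\le CR^{2-d}+h^{-1}L^{-d}$.

The left side is at least $\beta R\,\cC(R)/4$, so $\cC(R)\lesssim R^{1-d}$. Also $|\cC'(0)|=\frac12\la[A,[H,A]]\ra\le CR^{-d}$ by \eqref{eq:density}. By convexity,
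\[
\la A^2\ra=\cC(0)\le\cC(R)+R|\cC'(0)|\lesssim R^{1-d}.
\]

For the second claim, note that $\E u_Q^2=\la a^*(\varphi)a(\varphi)\ra$ and
\[
\E[u_Q|X'=n]=\frac{(a(\varphi)\psi)(n)}{\psi(n)},\qquad\text{where }\psi=K_\beta(\cdot,n).
\]
By \eqref{eq:logconc}, the square of this conditional expectation has mean at least $\la a(\varphi)^2\ra$. Hence
\[
\E\Var(u_Q|X')\le\la a^*(\varphi)a(\varphi)\ra-\la a(\varphi)^2\ra\le\tfrac12\la A^2\ra.\tag*{\qed}
\]

\section{Adding and moving particles}\label{sec:ratio}

In this section we prove Lemma~\ref{lem:ratio}. From Section~\ref{sec:poincare} we use only \eqref{eq:logconc}. Fix $t$, and write $X=X_t$, $\psi=\psi_t$, $\wt\psi=\wt\psi_t$ and $\nu=\psi\wt\psi$. Then
\[
P(n):=\Prob(X=n|X_0)\ \propto\ \nu(n)/n!\,.
\]
Let $\cX_k$ be the set of configurations with $\|n-X\|_1\le k$; the integer $k$ never depends on $\beta$. An event is \emph{overwhelming} if its complement has negligible probability. We write $\xi\approx\zeta$ if $\beta^{-\eps}\le\xi/\zeta\le\beta^\eps$ is overwhelming for every $\eps>0$. All bounds are uniform in the sites involved, so we may take union bounds over sites.

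\subsection{A priori bounds and local moves}

Divide $\Lambda$ into cubic \emph{cells} of side $r$. In the time window $[t-\sigma,t+\sigma]$, let $\bar n_y$ be the time average of $X_s(y)$. Let $J_y$ be the number of jumps, births and deaths involving the site $y$. At most $\Xi_y=\bar n_y+J_y$ particles visit $y$ during the window, and at least $\bar n_y-J_y$ stay there throughout. The next lemma is proved in Appendix~\ref{app:apriori}.

\begin{lemma}\label{lem:apriori}
Let $0<\sigma\le1/2$. The following holds, with constants in (i) and (ii) that depend only on $d$ and $g$.

(i) If $0\le\lambda_y\le2d$, then $\E\exp\big(\sum_y\lambda_y(J_y+2\sigma\bar n_y)\big)\le\exp\big(C\sigma U^{-1}\sum_y\lambda_y\big)$.

(ii) For a set $\mathcal A$ of cells, $\Prob\big(\sum_{y\in Q}\bar n_y<c_1/U\text{ for all }Q\in\mathcal A\big)\le e^{-c\sigma|\mathcal A|/U}$.

(iii) If $\|n'-n\|_1\le k$, then $K_1(n',m)/K_1(n,m)\le C_k\big(h^{-1}(L^d+|n|+|m|)\big)^{2k}$.
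\end{lemma}

By (i), the number of particles on a site has bounded moments, and it is overwhelming that all these numbers are below $(\log\beta)^2$. The ratio $\psi(n)/\psi(X)$ is the conditional expectation of $K_1(n,X_{t-1})/K_1(X,X_{t-1})$ given $X_0$ and $X$. A similar formula holds for $\wt\psi$. By (iii) and Jensen's inequality, these ratios and their inverses have all moments bounded by powers of $\beta$, for $n\in\cX_k$. It is therefore enough to prove that
\begin{equation}\label{eq:goal}
\psi(n)\approx\psi(X),\qquad\wt\psi(n)\approx\wt\psi(X)\qquad\text{for }n\in\cX_3 .
\end{equation}

These moment bounds also give a \emph{transfer principle}. Let $E$ be a set of configurations depending on $X_0$, and let $\|v\|_1\le k$. By Cauchy--Schwarz,
\[
\Prob(X+v\in E)\le\Big(\E\,\frac{P(X)}{P(X+v)}\1_{X+v\ge0}\Big)^{1/2}\Prob(X\in E)^{1/2}\le\beta^{C_k}\Prob(X\in E)^{1/2}.
\]
So a property that is overwhelming for $X$ is overwhelming simultaneously for all $n\in\cX_k$.

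\begin{lemma}\label{lem:local}
If $n,n'\in\cX_k$ satisfy $|n|=|n'|$ and differ only inside a ball of radius $(\log\beta)^{0.8}$, then $\nu(n)\approx\nu(n')$.
\end{lemma}

\begin{proof}
Take $\sigma=(\log\beta)^{-2}$. Let $\cO$ be the event that, in the window, no site is visited by more than $1/\sigma$ particles and no particle jumps more than $1/\sigma$ times. This event is overwhelming. For the second condition, note that a particle with $l=\lfloor1/\sigma\rfloor$ jumps traces one of $L^d(2d)^l$ walks, on whose sites $\sum_yJ_y\ge l$. For each walk, (i) bounds the probability of this by $Ce^{-2dl}$.

Let $x\sim y$, and consider world lines in $\cO$ with $X=n$ and $n_x\ge1$. Choose a particle at $x$ at time $t$, and times $s\in(t-\sigma,t)$ and $s'\in(t,t+\sigma)$. Translate the part of its path between $s$ and $s'$ by $y-x$. This adds a jump at each of the times $s,s'$ at which the particle is alive.

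The new world lines have $X=n-x+y$, and their weight is at least $e^{-2U}$ times the old one. Each of them arises in at most $C\sigma^{-3}$ ways, since it suffices to specify the particle and the added jumps. Integrating over $s$ and $s'$, we get
\[
\sigma^2\,\Prob(X=n,\cO|X_0)\le C\sigma^{-3}P(n-x+y).
\]
By Markov's inequality, $\Prob(\cO|X,X_0)\ge1/2$ is overwhelming. Hence so is the bound $\nu(X-x+y)\ge(\log\beta)^{-C}\nu(X)$. By the transfer principle we may iterate it. The configurations $n$ and $n'$ are joined by at most $C_k(\log\beta)^{0.8}$ such moves, in either direction, and the total factor is $\beta^{o(1)}$.
\end{proof}

\subsection{Independent particles}

In this subsection and the next, $c$ and $C$ depend only on $d$ and $g$. Let $|z|$ be the graph distance from $z$ to $0$. For a small $\tau=\tau(d,g)$ chosen below, put
\[
\delta_z=\tau e^{-\sqrt{|z|}},\qquad\pi(z)\propto\big(\delta_z^{|z|}/|z|!\big)^2,\qquad\sum_z\pi(z)=1 .
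\]
Changing $|z|$ by $l$ changes $\log\pi(z)$ by at most $Cl\sqrt{|z|+l}$. With Young's inequality, this gives
\begin{equation}\label{eq:pi}
e^{-C(1+|z|^{3/2})}\le\pi(z)\le Ce^{-|z|^{3/2}},\qquad\sum_z\frac{\pi(z-v)^2}{\pi(z)}\le e^{C(1+|v|^{3/2})}.
\end{equation}

\begin{lemma}\label{lem:free}
On an enlarged probability space, there are a $\sigma$-field $\cE\supset\sigma(X_0)$ and an $\cE$-measurable family of \emph{free particles} $p$, with \emph{homes} $x_p\in\Lambda$, such that:

(a) Given $\cE$, the configuration $X$ is a fixed configuration plus one particle at $z_p$ for each $p$. The $z_p$ are independent, with laws $\pi(\cdot-x_p)$.

(b) Call a cell \emph{good} if it contains at least $c/U$ homes, counted with multiplicity. For every set $\mathcal A$ of cells, $\Prob(\text{no cell in }\mathcal A\text{ is good})\le2^{-|\mathcal A|}$.
\end{lemma}

\begin{proof}
Use the window $[t-\tau,t+\tau]$. A particle that starts at $x_p$ is \emph{simple} if, for some $z$, it does the following. It goes to $x_p+z$ along a fixed shortest path during $(t-\delta_z,t)$, it returns along the same path during $(t,t+\delta_z)$, and it has no other event. Particles that stay at one site are simple, with $z=0$. Without interaction, the paths with a given $z$ have total weight proportional to $\pi(z)$.

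Let $V_{pp'}$ be $U$ times the time that $p$ and $p'$ spend on the same site. If $p$ is simple, then
\[
V_{pp'}\le\bar V_{pp'}:=4U\tau\sum_ye^{-\sqrt{|y-x_p|/2}}.
\]
The sum has the single term $y=x_{p'}$ if $p'$ is simple; otherwise it runs over the sites visited by $p'$. Note that $\bar V$ does not depend on the paths of the simple particles.

Given the world lines, \emph{link} each pair that contains a simple particle, independently, with probability $1-e^{V_{pp'}-\bar V_{pp'}}\le\bar V_{pp'}$. A simple particle without links is \emph{free}. Let $\cE$ record the world lines outside the window, the starting sites, the set of simple particles, the links, and the paths of all particles that are not free. In the joint weight, an unlinked pair contributes the factor $e^{-\bar V_{pp'}}$. So the free particles do not interact, and (a) follows.

For (b), let $\Theta_x=\sum_ye^{-\sqrt{|y-x|/2}}\,\Xi_y$, so that $\sum_{p'}\bar V_{pp'}\le4U\tau\Theta_{x_p}$. Consider the following defects of a cell $Q$:
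\begin{enumerate}
\item $\sum_{y\in Q}\bar n_y<c_1/U$;
\item $\sum_{y\in Q}J_y>c_1/(2U)$;
\item $\max_{x\in Q}\Theta_x>C_1/U$.
\end{enumerate}
For each defect, the probability that all cells of $\mathcal A$ have it is at most $e^{-c|\mathcal A|/U}$. For the first, this is Lemma~\ref{lem:apriori}(ii). For the second, use (i) with $\lambda_y=1$ on these cells and take $\tau$ small. For the third, use (i) with $\lambda_y=c\sum_xe^{-\sqrt{|y-x|/2}}$, summed over the sites of these cells, and take $C_1$ large, independently of $\tau$.

In a cell without these defects, select $l=\lceil c_1/(2U)\rceil$ particles that do not move. The fourth defect is that at least half of them have a link. If this happens in every cell of $\mathcal A$, then at least $l|\mathcal A|/4$ links touch the selected particles. Given the world lines, the links are independent, and the expected number of such links is at most $4\tau C_1l|\mathcal A|$. For small $\tau$, Chernoff's bound again gives probability at most $e^{-c|\mathcal A|/U}$.

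A cell with none of the four defects is good. If no cell of $\mathcal A$ is good, then a quarter of them share a defect. This has probability at most $4\cdot2^{|\mathcal A|}e^{-c|\mathcal A|/(4U)}\le2^{-|\mathcal A|}$ for small $U$.
\end{proof}

\subsection{Long moves}

\begin{lemma}\label{lem:chain}
Fix $k$, and let $x,y$ lie in different cells on a line parallel to a coordinate axis. There are an overwhelming event $\cO$ and, on $\cO$, distinct random free particles with positions $z^1,\dots,z^k$, with the following properties. It is overwhelming that all $z^\alpha$ are within distance $(\log\beta)^{0.8}$ of $x$. Moreover, $\hat X=X-\sum_\alpha z^\alpha+ky$ satisfies
\[
\Prob(\hat X\in E,\ \cO)\lesssim\Prob(X\in E)^{1/2}
\]
for every set $E$ depending on $X_0$.
\end{lemma}

\begin{proof}
We measure distances in units of cells. A \emph{layer} is a hyperplane of cells orthogonal to the line. Number the layers $0,\dots,N$ from $x$ to $y$ along the shorter arc. The \emph{donor} of a cell $Q$ is the nearest good cell in its layer, with ties broken by a fixed rule. Call its distance $j(Q)$.

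Let $\ell=\lceil(\log\beta)^{0.6}\rceil$, and let $\cO$ be the event that $j(Q)\le\ell$ for all $Q$. Since $d-1\ge2$, Lemma~\ref{lem:free}(b) shows that $\cO$ is overwhelming. It also shows the following. For any $l$ cells whose discs of radius $\ell$ in their own layers are disjoint,
\begin{equation}\label{eq:holes}
\E\,\1_\cO\exp\Big(C\sum_Qj(Q)^{3/2}\Big)\le\Big(\sum_{j\ge0}e^{Cj^{3/2}}2^{-cj^2}\Big)^l\le(C')^l .
\end{equation}

\emph{Routes.} For $0\le i\le N$ define a transverse displacement
\[
\Sigma(i)=\sum_{e\ge0}2^{3e/4}\sum_b\xi_{e,b}\,\big(1-|2^{-e}i-b|\big)_+ .
\]
The inner sum is over the integers $b$ for which the tent function is supported in $[0,N]$. The $\xi_{e,b}$ are independent and uniform in $[-1,1]^{d-1}$. Then $\Sigma$ is $C$-Lipschitz and $|\Sigma(i)|\le C\min(i,N-i)^{3/4}$.

Let $0=i_0<i_1<\dots<i_l<N$, and put $g_a=\min(i_a-i_{a-1},N-i_a)$. If $g_a\ge4$, there is a tent supported in $(i_{a-1},N)$ whose contribution at $i_a$ has amplitude at least $cg_a^{3/4}$. We integrate out the corresponding coefficients in the order $a=l,\dots,1$. For an independent copy $\Sigma'$, this gives
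\begin{equation}\label{eq:EIT}
\sum_{0<i_1<\dots<i_l<N}\E\prod_{a=1}^le^{-|\Sigma(i_a)-\Sigma'(i_a)|}\le\sum_{0<i_1<\dots<i_l<N}\prod_{a=1}^lCg_a^{-3/2}\le(C')^l .
\end{equation}

Take independent copies $\Sigma^\alpha$, $1\le\alpha\le k$, and a transverse unit vector $\mathbf e$. Let $\gamma_i^\alpha$ be the cell of layer $i$ whose offset from the line is the rounding of
\[
\alpha\big(10\ell+\min(i,N-i)/k\big)\mathbf e+\Sigma^\alpha(i).
\]
The steps of these routes are bounded independently of $k$. For large $\beta$, routes with different $\alpha$ are more than $4\ell$ apart in each layer, for all values of the random coefficients.

On $\cO$, choose $p_i^\alpha$ uniformly among the free particles with home in the donor of $\gamma_i^\alpha$. Let $z^\alpha$ be the position of $p_0^\alpha$. By \eqref{eq:pi}, it is overwhelming that $z^\alpha$ is within the stated distance of $x$.

\emph{Change of measure.} Given $\cE$ and these choices, let
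\[
W=\prod_{\alpha=1}^k\bigg[\frac{\1(z_{p_N}=y)}{\pi(y-x_{p_N})}\prod_{i<N}\frac{\pi(z_{p_i}-x_{p_{i+1}})}{\pi(z_{p_i}-x_{p_i})}\bigg],\qquad p_i=p_i^\alpha .
\]
Tilting by $W$ gives each particle of a chain the law of its successor, and it puts the last one at $y$. So under the tilted measure, $X$ has the law of $\hat X$. If $\bar W$ is the average of $W$ over the choices, then
\[
\Prob(\hat X\in E,\cO)=\E\,\bar W\1_\cO\1_{X\in E}.
\]
It remains to prove that $\E\,\bar W^2\1_\cO\lesssim1$.

Take two independent sets of choices, and integrate $WW'$ over the positions $z_p$. The pair $(\alpha,i)$ contributes a factor $1$ unless both choices use the same particle. In that case \eqref{eq:pi} bounds the factor. For $i\in\{0,N\}$ it is at most $e^{C_k\ell^{3/2}}\lesssim1$. For $0<i<N$ it is at most
\[
\exp C\big(1+j_i^{3/2}+j_{i+1}^{3/2}+(j_i')^{3/2}+(j_{i+1}')^{3/2}\big),
\]
where $j_i$ and $j_i'$ are the donor distances of the two routes $\gamma,\gamma'$. Given $\cE$ and the routes, these coincidences are independent. Each has probability at most
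\[
CU\,\1\big(|\gamma_i-\gamma_i'|\le j_i+j_i'\big)\le CUe^{j_i+j_i'-|\gamma_i-\gamma_i'|}.
\]

Expand the product over $(\alpha,i)$ according to the set of coincidences. Average over $\cE$ by \eqref{eq:holes}, using Cauchy--Schwarz to separate the two sets of routes. Then average over the routes by \eqref{eq:EIT}. We obtain
\[
\E\,\bar W^2\1_\cO\lesssim\Big(\sum_{l\ge0}(CU)^l\Big)^k .
\]
Since $C$ does not depend on $k$, the series converges for $U\le U_0(d,g)$.
\end{proof}

\begin{lemma}\label{lem:global}
If $n,n'\in\cX_k$ and $|n|=|n'|$, then $\nu(n)\approx\nu(n')$.
\end{lemma}

\begin{proof}
Let $x,y$ be as in Lemma~\ref{lem:chain}, and let $\eps>0$. Consider the event $\mathcal B$ that $X(x)\ge1$ and $\nu(X-x+y)\le\beta^{-\eps}\nu(X)$. Apply Lemma~\ref{lem:chain} with an arbitrary integer $l$ in place of $k$, and put $n=X-\sum_\alpha z^\alpha+lx$.

By Lemma~\ref{lem:local}, $\nu(n)\approx\nu(X)$ and $\nu(n-x+y)\approx\nu(X-x+y)$. By \eqref{eq:logconc}, the sequence $i\mapsto\nu(n-ix+iy)$, $0\le i\le l$, is log-concave. Therefore
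\[
\frac{\nu(\hat X)}{\nu(n)}\le\Big(\frac{\nu(n-x+y)}{\nu(n)}\Big)^l .
\]
On $\mathcal B$, apart from an event of negligible probability, it follows that $P(\hat X)\le\beta^{-(l-1)\eps}P(X)$.

Let $E$ be the set of all configurations $\hat m=m-\sum_\alpha z^\alpha+ly$ such that the $z^\alpha$ are within distance $(\log\beta)^{0.8}$ of $x$ and $P(\hat m)\le\beta^{-(l-1)\eps}P(m)$. Each $m$ produces at most $(\log\beta)^{Cl}$ of them, so $P(E)\lesssim\beta^{-(l-1)\eps}$. Lemma~\ref{lem:chain} gives
\[
\Prob(\mathcal B)\lesssim\beta^{-(l-1)\eps/2}.
\]
Since $l$ is arbitrary, $\Prob(\mathcal B)$ is negligible.

For $x,y$ in the same cell, the same conclusion is contained in Lemma~\ref{lem:local}. Any two configurations as in the statement are joined by a bounded number of moves parallel to the axes. The transfer principle completes the proof.
\end{proof}

\subsection{Proof of Lemma \ref{lem:ratio}}

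We first allow the number of particles to change. Call a particle \emph{transient at $y$} if it is born at $y$ during $(t-h,t)$, does not jump, and dies during $(t,t+h)$. Given all other world lines, the families of transient particles at different sites are independent.

Adding one such particle at $y$, with uniform birth and death times, changes $\Prob$ by the density
\[
W_y=h^{-4}\sum_{p\text{ transient at }y}\exp\int_{\text{life of }p}\big(2d-\mu+U(X_s(y)-1)\big)ds .
\]
Its conditional mean given the non-transient world lines is $1$. By Lemma~\ref{lem:apriori}(i), $\|W_y\|_p\le C_ph^{-4}$ for large $\beta$. The Marcinkiewicz--Zygmund inequality gives
\[
\Big\|L^{-d}\sum_yW_y-1\Big\|_p\le C_ph^{-4}L^{-d/2}\le C_ph^2 .
\]
Moreover, $\E[W_y|X,X_0]=X(y)\,\nu(X-y)/\nu(X)$. It is therefore overwhelming that
\begin{equation}\label{eq:ghost}
\frac12\le L^{-d}\sum_yn_y\frac{\nu(n-y)}{\nu(n)}\le2
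\end{equation}
holds for $n=X$, and by transfer for all $n\in\cX_k$.

We have $|X|\approx L^d$. The upper bound follows from Lemma~\ref{lem:apriori}(i), and the lower bound holds on the event $\cO$ of Lemma~\ref{lem:chain}. By Lemma~\ref{lem:global}, the ratios in \eqref{eq:ghost} are all comparable in the sense of $\approx$. Hence each of them is $\approx1$, and
\begin{equation}\label{eq:nu}
\nu(n)\approx\nu(X)\qquad\text{for all }n\in\cX_k .
\end{equation}

It remains to separate the two factors of $\nu$. Let $\omega=\psi(X+x)/\psi(X)$ and $\wt\omega=\wt\psi(X+x)/\wt\psi(X)$. By \eqref{eq:logconc}, $\wt\psi(X+kx)\le\wt\omega^k\wt\psi(X)$. With \eqref{eq:nu}, it is overwhelming that
\[
\wt\omega^{-k}\le\beta\,\frac{\psi(X+kx)}{\psi(X)} .
\]
The last ratio has expectation $\la a_x^k\ra\le\la n_x^k\ra^{1/2}\le C_k$. Since $k$ is arbitrary, Markov's inequality shows that $\wt\omega\ge\beta^{-\eps}$ is overwhelming for every $\eps$. The same holds for $\omega$. As $\omega\wt\omega\approx1$, we conclude that $\omega\approx\wt\omega\approx1$. The transfer principle now gives \eqref{eq:goal}.\qed

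\appendix

\section{Proof of Lemma \ref{lem:apriori}}\label{app:apriori}

Let $H'$ be obtained from $H$ by making the symmetric hopping amplitudes, the fields and the chemical potentials $\mu_y$ depend on the position. We assume that they are bounded in terms of $d$ and $g$, and that the amplitudes and fields are nonnegative. Let $\la\cdot\ra'$ be its Gibbs state at a temperature $T\le1$.

By Jensen's inequality in an eigenbasis,
\[
\la a_x^*[H',a_x]\ra'\ge T\la n_x\ra'\log\frac{\la n_x\ra'}{\la n_x\ra'+1}\ge-T .
\]
Evaluating the commutator at a site of maximal density $\rho'$ gives $U\rho'(\rho'-1)\le C(\rho'+1)$. Hence
\begin{equation}\label{eq:density}
\la n_x\ra'\le C/U\qquad\text{for all }x .
\end{equation}

If the hopping amplitudes are those of $H$, positivity of $\la[a(\varphi),[H',a^*(\varphi)]]\ra'$ gives, for real $\varphi$,
\begin{equation}\label{eq:lowdensity}
2U\sum_y\varphi_y^2\la n_y\ra'\ge\sum_y\mu_y\varphi_y^2-\la\varphi,-\Delta\varphi\ra .
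\end{equation}
We choose $r$ so that a cube of side $r$ supports a normalized $\varphi$ with $\la\varphi,-\Delta\varphi\ra\le g/8$.

Finally, the inequalities of H\"older and Peierls--Bogoliubov imply
\begin{equation}\label{eq:holder}
Z^{-1}\tr e^{-2\sigma H'}e^{-(\beta-2\sigma)H}\le\big(Z^{-1}\tr e^{-\beta H'}\big)^{2\sigma/\beta}\le\exp\big(2\sigma\la H-H'\ra'\big).
\end{equation}

For (i), multiply the hopping amplitudes by $e^{\lambda_x+\lambda_y}$ and the fields by $e^{\lambda_y}$, and take $\mu_y=\mu+\lambda_y$. The left side of \eqref{eq:holder} is then the expectation in (i). By \eqref{eq:density}, $\la H-H'\ra'\le CU^{-1}\sum_y\lambda_y$.

For (ii), take $\mu_y=\mu/2$ on the cells of $\mathcal A$. By \eqref{eq:lowdensity}, each of these cells contains at least $g/(16U)$ particles on average in $\la\cdot\ra'$. Put $c_1=g/32$. Then \eqref{eq:holder} gives
\[
\E\exp\Big(-\sigma\mu\sum_{Q\in\mathcal A}\sum_{y\in Q}\bar n_y\Big)\le e^{-2\sigma\mu c_1|\mathcal A|/U},
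\]
and (ii) follows from Markov's inequality.

For (iii), let $J$ be the total number of events of a path from $m$ to $n$ in unit time. Let $\E_{nm}$ be the expectation over such paths. Rescaling time gives
\[
\partial_t\log K_t(n,m)\big|_{t=1}=\E_{nm}\Big[J-\int_0^1V\Big]\le\E_{nm}J+CL^d .
\]
By Jensen's inequality, $\E_{nm}J\le\log(K_1'/K_1)(n,m)$, where $K'$ is the kernel with every $\kappa_{jk}$ multiplied by $e$. The lower bound $-CL^d$ on the corresponding Hamiltonian gives $K_1'(n,m)\le\sqrt{n!\,m!}\,e^{CL^d}$. The paths in which all particles die before time $1/2$, and the new ones are born afterwards, give
\[
K_1(n,m)\ge(h/2)^{|n|+|m|}e^{-C(|n|+|m|)^2}.
\]
From $\partial_tK_t=-HK_t$ and \eqref{eq:Hform}, we conclude that
\[
h\,\frac{K_1(n+x,m)+n_xK_1(n-x,m)}{K_1(n,m)}\le C(L^d+|n|+|m|)^2\log(2/h).
\]
Iterating this bound proves (iii).\qed

\section{Proof of Proposition \ref{prop:loc}}\label{app:loc}

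We may assume $T>0$, since the case $T=0$ follows by taking limits. By \eqref{eq:density}, the derivative of $T\log Z$ with respect to one hopping amplitude, or to the field at one site, is bounded. So switching off the field changes the pressure by at most $Ch$. Cutting a torus of side $L$, or of any multiple of $L$, into cubes of side $L$ changes it by at most $C/L$. This proves the second statement.

By equivalence of ensembles \cite{Ruelle}, $f(\rho,T)=\sup_\mu[\mu\rho-p(\mu,T)]$. On the torus at $h=0$, the density $\rho'$ satisfies $\rho'\ge\mu/(2U)$, by \eqref{eq:lowdensity} with constant $\varphi$. The inequality that led to \eqref{eq:density}, together with translation invariance and $-\Delta\ge0$, gives
\[
U\rho'(\rho'-1)\le\mu\rho'+T .
\]
For small $U$, we thus have $\rho'\ge\rho$ at $\mu=2g$ and $\rho'\le\rho$ at $\mu=g/2$. Since $p$ is convex in $\mu$, the supremum is attained between these two values.\qed

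\end{document}
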